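\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\bsf}{\boldsymbol{f}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
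\newcommand{\wrt}[1]{\,\mathrm{d}#1}

\begin{document}

\title[Polynomial inverse theorems]{Polynomial inverse theorems for multilinear correlations \\ and parallel repetition of XOR games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the correlation of $k$ bounded functions under the $n$th power of a fixed distribution $\mu$ on a product of $k$ finite sets.
When $\mu$ has no abelian embedding, we show that the correlation is at most a fixed power of the noise stability of each function.
When $k=3$ and $\mu$ is only pairwise connected, the same holds after the function is multiplied by a suitable product function.
These are the inverse theorems of Bhangale, Khot, Liu and Minzer, with polynomial bounds in place of exponential and iterated exponential ones, and they are optimal apart from the value of the exponent.
The main tool is an inequality with constant $1$ on a power of the unitary group, which also gives a dimension-free inverse theorem for the product test of Harrow and Montanaro.
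As an application, we prove exponential decay under parallel repetition for all pairwise connected three-player XOR games.
\end{abstract}

\maketitle

\section{Introduction}

Multilinear averages on high-dimensional product spaces arise in the study of constraint satisfaction problems, multiplayer games and density theorems; see, for example, \cite{Mos10, BKM1, BBKLM, BKLM-lines}.
Inequalities of Brascamp--Lieb type bound such an average by the sizes of the functions involved.
An inverse theorem describes the functions for which the average is not negligible.

The aim of this paper is to find the correct quantitative form of two inverse theorems of this kind.
In both, characters of abelian groups are the only obstruction to decay.
We show that, once the characters are accounted for, the average decays exponentially in the degree.

We first fix the terminology, then review what is known, and then state our results.

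\begin{defn}
A \emph{datum} is a probability measure $\mu$ on a product $\Sigma_1\times\dots\times\Sigma_k$ of finite sets whose marginals $\mu_j$ have full support.
We write $X$ for the support of $\mu$.
An \emph{input} $\bsf$ is a $k$-tuple of functions $f_j\colon\Sigma_j^n\to\mathbb{C}$ that are \emph{$1$-bounded}, that is, $|f_j|\leq1$.
Its \emph{correlation} is
\[
\Lambda(\bsf)=\E_{(x_1,\dots,x_k)\sim\mu^{n}}\prod_{j=1}^k f_j(x_j).
\]
A \emph{product function} on $\Sigma^n$ is a function $c\,\varphi_1\otimes\dots\otimes\varphi_n$, where the constant $c$ and the functions $\varphi_i$ on $\Sigma$ have modulus $1$.
\end{defn}

We always suppose that $k\geq3$; the case $k=2$ is covered by adding a one-point set $\Sigma_3$.
Constants may depend on $\mu$, but \emph{never} on $n$.

\begin{defn}
A datum is \emph{pairwise connected} if, whenever $j\neq l$, the bipartite graph on $\Sigma_j\sqcup\Sigma_l$ with edges $(x_j,x_l)$, where $x\in X$, is connected.
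An \emph{abelian embedding} is a family of maps $\sigma_j$ from $\Sigma_j$ to an abelian group, not all constant, such that $\sum_j\sigma_j(x_j)=0$ for all $x\in X$.
\end{defn}

A disconnected pair gives an embedding in $\Z$, so a datum with no embedding in $\Z$ is pairwise connected.
The converse fails, as is shown by the uniform measure on the triples of nonnegative integers with a given positive sum.

For a function $f$ on a product probability space, we write $f^{=d}$ for its Efron--Stein component of degree $d$, and define its \emph{noise stability} by
\[
\Stab_\rho(f)=\sum_{d}\rho^d\,\|f^{=d}\|_2^2 .
\]

Mossel \cite{Mos10} proved that the correlation decays exponentially in the degree when any two points of $X$ may be joined within $X$ by changing one entry at a time.
Bhangale, Khot and Minzer \cite{BKM1} observed that an abelian embedding, composed with a character, produces product functions of correlation $1$, one of which has arbitrarily small stability.
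They conjectured that there is no other obstruction, and treated the case $k=3$ in \cite{BKM2, BKM4}.

Bhangale, Khot, Liu and Minzer \cite{BKLM6} then considered \emph{all pairwise connected data with $k=3$}.
They showed that if $|\Lambda(\bsf)|\geq\epsilon$, then each $f_j$ correlates with a product function times a function of bounded degree.
Their proof introduces the swap norm, and its bounds are at least exponential in a power of $1/\epsilon$.
In \cite{BKLM7}, they proved the conjecture of \cite{BKM1} for \emph{all $k$}, with bounds that are iterated exponentials whose height grows with $k$.
These are the best general bounds known to us.
They leave open the problem of whether bounds of the strength of Mossel's hold in this generality, and this is the problem that we settle.

Our approach resembles that of Cowling, Li and Liang \cite{CLL26}, who proved that a normalised Brascamp--Lieb constant on a compact connected Lie group is either $1$ or infinite.
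They split the integral along a normal subgroup, treat the inner integrals as new inputs on the quotient, and argue by induction.
As each step has constant exactly $1$, the number of steps does not matter.
We use a similar scheme, though none of their theorems, on the group $\UU(q)^n$.
The swap norm is an $L^4$ norm on this group, and the new point is to divide the exponent $4$ unequally, as $3+1$.
The inequality on each normal factor then has constant $1$, with enough slack to select one factor of a product function.

To state the result, let $\cH$ be a finite-dimensional Hilbert space and take $f\in\cH^{\otimes n}$.
Let $\Pi_i$ be the orthogonal projection on $\cH^{\otimes n}\otimes\cH^{\otimes n}$ that symmetrises the two copies of the $i$th factor.
For a unit vector $\psi\in\cH$, put $M_{\psi,\rho}=\rho I+(1-\rho)\psi\psi^*$.
Define
\[
Q(f)=\|\Pi_1\cdots\Pi_n(f\otimes f)\|^2,
\qquad
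N_\rho(f)=\max_{\psi_1,\dots,\psi_n}\ip{(M_{\psi_1,\rho}\otimes\dots\otimes M_{\psi_n,\rho})f}{f}^{1/2}.
\]
Then $Q(f)^{1/4}$ is the swap norm.
The quantity $N_\rho(f)^2$ counts the mass of $f$ at Hamming distance $d$ from the best product vector with weight $\rho^d$.

\begin{thmA}
For all $\cH$, all $n$ and all $f\in\cH^{\otimes n}$,
\[
N_{1/2}(f)^4\leq Q(f)\leq\|f\|^3\,N_{39/40}(f).
\]
\end{thmA}

For a unit vector $f$, the number $Q(f)$ is the acceptance probability of the product test of Harrow and Montanaro \cite{HM13}.
That paper and \cite{SW22} relate $Q(f)$ to the distance from $f$ to a product vector when $Q(f)$ exceeds a fixed constant.
Theorem A determines $Q(f)$ up to a fixed power however small it is, and it does not involve $\dim\cH$.

Next come the two inverse theorems.

\begin{thmB}
Suppose that $k=3$ and that $\mu$ is pairwise connected.
There is a constant $C$ such that, for every input $\bsf$ and every $j$, some product function $P$ satisfies
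\[
|\Lambda(\bsf)|^C\leq\Stab_{1/2}(f_j\bar P).
\]
\end{thmB}

\begin{thmC}
Suppose that $\mu$ has no abelian embedding.
There is a constant $C$ such that, for every input $\bsf$ and every $j$,
\[
|\Lambda(\bsf)|^C\leq\Stab_{1/2}(f_j).
\]
\end{thmC}

Thus if $|\Lambda(\bsf)|\geq\epsilon$, then $f_j\bar P$, or $f_j$, has squared $L^2$ mass at least $\epsilon^C/2$ in degrees at most $1+C\log_2(1/\epsilon)$.
Only the value of $C$ can be improved.
Indeed, unless $x_j$ is independent of the other variables, there is an input with $n=1$, correlation $\beta\neq0$ and $\E f_j=0$.
Its $d$th tensor power has correlation $\beta^d$, and the $j$th function is homogeneous of degree $d$.

Our last result concerns games.
An \emph{XOR game} $\cG$ consists of a datum $\mu$, a finite abelian group $A$ and a map $t\colon X\to A$, which we extend coordinatewise to $X^n$.
The value of its $n$-fold repetition is
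\[
\val(\cG^n)=\max_{F_j\colon\Sigma_j^n\to A^n}\ \mu^n\Bigl\{x:\sum_jF_j(x_j)=t(x)\Bigr\}.
\]
Raz \cite{Raz98} proved exponential decay for all two-player games of value less than $1$.
For three players, exponential decay was proved for the GHZ game by Braverman, Khot and Minzer \cite{BrKM}, and for XOR games with no embedding in $\Z$ in \cite{BBKLM}.
For all pairwise connected three-player games, \cite{BBKLMM} gives the reciprocal of an iterated logarithm of $n$.

\begin{thmD}
Let $\cG$ be an XOR game with $\val(\cG)<1$.
Suppose either that $k=3$ and $\mu$ is pairwise connected, or that $\mu$ has no abelian embedding.
Then there exists $c>0$, depending only on $\cG$, such that $\val(\cG^n)\leq e^{-cn}$ for all $n$.
\end{thmD}

We do not treat data with a disconnected pair, nor data with $k\geq4$ that have an abelian embedding.

The paper is organised as follows.
Section \ref{sec:prelim} collects standard tools.
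Section \ref{sec:swap} contains the proof of Theorem A and its consequences for bounded functions.
In Section \ref{sec:corr} we prove Theorems B and C, and the final section is devoted to Theorem D.

\section{Preliminaries}\label{sec:prelim}

In this section, $(\Sigma,\pi)$ is a finite probability space with full support.
We often use the fact that inequalities $0\leq S_i\leq T_i$ between operators imply that $\bigotimes_iS_i\leq\bigotimes_iT_i$.

\subsection{Noise stability}
Let $T_\rho=\rho I+(1-\rho)\E$ on $L^2(\pi)$, so that $\Stab_\rho(f)=\ip{T_\rho^{\otimes n}f}{f}$.
To \emph{freeze} a coordinate is to fix it at a random value drawn from the underlying measure.
If each coordinate is frozen independently with probability $\rho$, then $\Stab_\rho(f)$ is the expected squared modulus of the mean of $f$ over the remaining, \emph{free}, coordinates.

Take $\rho,\rho'\in(0,1)$ and $C\geq1$ such that $\rho^C\leq\rho'$.
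By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\Bigl(\sum_d\rho^da_d\Bigr)^C\leq\sum_d(\rho')^da_d
\qquad\text{whenever $a_d\geq0$ and $\sum_da_d\leq1$}.
\end{equation}

The next lemma is the hypercontractive inequality $\Stab_\rho(F)\leq\|F\|_s^2$, which holds for some $s\in(1,2)$ depending only on $\pi$ and $\rho$ (see \cite[Chapter 10]{OD14}), followed by H\"older's inequality.

\begin{lem}\label{lem:hyper}
For each $\rho\in[0,1)$ there exists $\theta\in(0,1)$ such that
$\Stab_\rho(F)\leq\|F\|_1^{2\theta}\|F\|_2^{2-2\theta}$
for all $n$ and all functions $F$ on $\Sigma^n$.
\end{lem}

\subsection{Box forms}
For a function $F(y_1,\dots,y_r,x)$ and two values $y^0$ and $y^1$ of $y=(y_1,\dots,y_r)$, put
\[
\Delta_yF(x)=\prod_{\omega\in\{0,1\}^r}\mathcal{C}^{|\omega|}F(y_1^{\omega_1},\dots,y_r^{\omega_r},x),
\]
where $\mathcal{C}$ is complex conjugation; if $r=0$, then $\Delta_yF=F$.
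Suppose that the variables are independent and that each $b_l$ is $1$-bounded and does not depend on $y_l$.
Then $r$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:box}
\Bigl|\E\,F\prod_{l=1}^rb_l\Bigr|^{2^r}\leq\E_{y^0,y^1}\E_x\,\Delta_yF(x).
\end{equation}

\begin{defn}
Let $S_1,\dots,S_r$ be positive semidefinite Markov operators on $L^2(\pi)$, and let $f$ be a function on $\Sigma^n$.
Colour the $n$ coordinates independently and uniformly with $r$ colours, and let $y_l$ be the block of colour $l$.
Independently in each coordinate of colour $l$, draw $y^0$ from $\pi$ and obtain $y^1$ from it by one step of $S_l$.
We put $\Box(f;S_1,\dots,S_r)=\E\,\Delta_yf$ and $\Box_{r,\rho}(f)=\Box(f;T_\rho,\dots,T_\rho)$.
\end{defn}

\begin{lem}\label{lem:mono}
If $S_l\leq T_\rho$ for all $l$, then $0\leq\Box(f;S_1,\dots,S_r)\leq\Box_{r,\rho}(f)$.
\end{lem}

\begin{proof}
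Fix the colouring and the values of $y^0$ and $y^1$ outside block $l$.
The remaining average has the form $\ip{S_l^{\otimes m}h}{h}$, which is nonnegative and increases with $S_l$.
So we may replace the operators one at a time.
\end{proof}

A \emph{random $r$-frame of rate $p$} gives each coordinate, independently, each of the colours $1,\dots,r$ with probability $p$, and freezes it with probability $1-rp$.
Thus $\Box_{r,\rho}(f)$ is the average of $\Delta_yf$ over a random $r$-frame of rate $(1-\rho)/r$ and \emph{independent} $y^0$ and $y^1$.

\subsection{Additive energy}
The following combines the Balog--Szemer\'edi--Gowers theorem with the Pl\"unnecke--Ruzsa inequality; see \cite[Chapters 2 and 6]{TV06}.

\begin{thm}\label{thm:bsg}
For each $m\geq 1$ there is a constant $C_m$ with the following property.
Let $\Gamma$ be a nonempty finite subset of an abelian group in which $\gamma_1+\gamma_2=\gamma_3+\gamma_4$ has $\eta|\Gamma|^3$ solutions, and let $K=(2/\eta)^{C_m}$.
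Then there is a subset $\Gamma'$ of $\Gamma$ such that $|\Gamma'|\geq|\Gamma|/K$ and the $(m+1)$-fold sumset of $\Gamma'$ has at most $K|\Gamma'|$ elements.
\end{thm}

\section{The swap norm on powers of the unitary group}\label{sec:swap}

Let $q=\dim\cH$, let $\UU$ be the unitary group of $\cH$, and fix a unit vector $e\in\cH$.
We give $\UU$ the Haar measure of total mass $q(q+1)/2$.
By Schur's lemma, $\int_\UU(ue\otimes ue)(ue\otimes ue)^*\wrt u$ is the projection onto the symmetric tensors.

Let $\cK$ be another finite-dimensional Hilbert space.
For $h\in\cH^{\otimes n}\otimes\cK$ and $u\in\UU^n$, let $\hat h(u)\in\cK$ be the contraction $(u_1e\otimes\dots\otimes u_ne)^*h$.
Our normalisation gives
\begin{equation}\label{eq:L4}
Q(f)=\int_{\UU^n}|\hat f(u)|^4\wrt u\qquad\forall f\in\cH^{\otimes n},
\end{equation}
and, for unit vectors $\xi\in\cH$ and $\zeta\in\cH\otimes\cK$,
\begin{equation}\label{eq:schur}
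\int_\UU|\hat\xi(u)|^2\,\|\hat\zeta(u)\|^2\wrt u=1-\tfrac12\|R_\xi\zeta\|^2 .
\end{equation}
Here $R_\xi=I-\xi\xi^*$, and all operators on $\cH$ act trivially on $\cK$.
With the same convention, we define $N_\rho(h)$ as in the introduction.
If $\psi$ is another unit vector, then $\|R_\psi-R_\xi\|^2=1-|\ip\xi\psi|^2$, whence
\begin{equation}\label{eq:triangle}
R_\psi\leq2R_\xi+2\bigl(1-|\ip\xi\psi|^2\bigr)I .
\end{equation}

\begin{lem}\label{lem:gauss}
Let $\gamma$ be a standard complex gaussian vector in $\cH$, so that $\E\gamma\gamma^*=I$.
For all unit vectors $\xi$ and $\xi'$,
\[
\E_\gamma|\ip\xi\gamma|\,|\ip{\xi'}\gamma|\leq1-\tfrac15\bigl(1-|\ip\xi{\xi'}|^2\bigr).
\]
\end{lem}

\begin{proof}
We may suppose that $r=\ip\xi{\xi'}$ is nonnegative.
Then $\ip\xi\gamma$ and $\ip{\xi'}\gamma$ are $r$-correlated gaussians in $\mathbb{R}^2$.
The function $z\mapsto|z|$ has mean $\sqrt\pi/2$ and second moment $1$.
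It is even, so its Hermite expansion has no terms of degree $1$.
Hence the expectation is at most $\pi/4+(1-\pi/4)r^2$, and $1-\pi/4>1/5$.
\end{proof}

Here is the central inequality.
The space $\cK$ allows the induction to retain the factors that have already been treated.

\begin{prop}\label{prop:main}
For all $\cK$, all $g\in\cH^{\otimes n}$ and all $h\in\cH^{\otimes n}\otimes\cK$,
\begin{equation}\label{eq:main}
\int_{\UU^n}|\hat g(u)|^3\,\|\hat h(u)\|\wrt u\leq\|g\|^3\,N_{39/40}(h).
\end{equation}
\end{prop}

\begin{proof}
We omit the subscript $39/40$ and use induction on $n$.
Equality holds when $n=0$.

Suppose that $n\geq1$.
For $v\in\UU^{n-1}$, let $G(v)\in\cH$ and $H(v)\in\cH\otimes\cK$ be the results of contracting the factors $2,\dots,n$ of $g$ and $h$.
Put
\[
Z=\int_{\UU^{n-1}}\|G(v)\|^3\|H(v)\|\wrt v .
\]
We may suppose that $Z>0$.
In this proof, $\E_v$ and $\|\cdot\|_p$ refer to the probability measure $Z^{-1}\|G\|^3\|H\|\wrt v$.
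Define
\[
\xi=\frac{G}{\|G\|},\qquad\zeta=\frac{H}{\|H\|},\qquad
s=\E_v\|R_\xi\zeta\|^2,\qquad
V=1-\E_v\E_{v'}|\ip{\xi(v)}{\xi(v')}|^2 .
\]

First we integrate over the normal subgroup $\UU$ given by the first factor.
By the Cauchy--Schwarz inequality and \eqref{eq:schur},
\[
\int_\UU|\hat\xi|^3\|\hat\zeta\|
\leq\Bigl(\int_\UU|\hat\xi|^4\Bigr)^{1/2}\Bigl(\int_\UU|\hat\xi|^2\|\hat\zeta\|^2\Bigr)^{1/2}
\leq1-\tfrac14\|R_\xi\zeta\|^2 .
\]
Therefore the left hand side of \eqref{eq:main} is at most $Z(1-s/4)$.

Next we choose the first factor of the product vector.
Let $\psi$ be a unit eigenvector for the largest eigenvalue of $D=\E_v\xi\xi^*$.
As $\tr D=1$, this eigenvalue is at least $\tr D^2=1-V$, that is, $\E_v|\ip\xi\psi|^2\geq1-V$.
Put $Y=\ip{M_\psi\zeta}{\zeta}=1-\|R_\psi\zeta\|^2/40$.
Then $0\leq Y\leq1$, and by \eqref{eq:triangle},
\begin{equation}\label{eq:Y}
\E_vY\geq1-\frac{s+V}{20}.
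\end{equation}

Now we pass to the quotient $\UU^{n-1}$.
Apply $M_\psi^{1/2}$ to the first factor of $h$, and regard the result $h'$ as an element of $\cH^{\otimes(n-1)}\otimes(\cH\otimes\cK)$.
Then $\|\widehat{h'}\|=\|H\|Y^{1/2}$ and $N(h')\leq N(h)$.
For $\gamma\in\cH$, let $g_\gamma\in\cH^{\otimes(n-1)}$ be the contraction of the first factor of $g$ with $\gamma$, and put $W_\gamma=|\ip\xi\gamma|\,Y^{1/6}$.
The inductive hypothesis for $g_\gamma$ and $h'$, raised to the power $2/3$, implies that
\begin{equation}\label{eq:ind}
Z^{2/3}\|W_\gamma\|_3^2\leq\|g_\gamma\|^2N(h)^{2/3}.
\end{equation}
H\"older's inequality and the inequality of arithmetic and geometric means give
\[
\|W_\gamma\|_2^2\leq\|W_\gamma\|_1^{1/2}\|W_\gamma\|_3^{3/2}
\leq\tfrac14\|W_\gamma\|_1^2+\tfrac34\|W_\gamma\|_3^2 .
\]
Let $\gamma$ be a standard complex gaussian vector.
Then $\E_\gamma\|g_\gamma\|^2=\|g\|^2$ and $\E_\gamma\|W_\gamma\|_2^2=\E_vY^{1/3}\geq\E_vY$, while $\E_\gamma\|W_\gamma\|_1^2\leq1-V/5$ by Lemma \ref{lem:gauss}.
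From \eqref{eq:Y},
\[
\E_\gamma\|W_\gamma\|_3^2\geq\frac43\Bigl(1-\frac{s+V}{20}\Bigr)-\frac13\Bigl(1-\frac V5\Bigr)=1-\frac s{15}.
\]
Averaging \eqref{eq:ind}, we find that $Z(1-s/15)^{3/2}\leq\|g\|^3N(h)$.
As $(1-s/15)^{3/2}\geq1-s/10\geq1-s/4$, the induction closes.
\end{proof}

The role of $V$ here resembles that of the variance in correlation rounding \cite{BRS11}: either $\xi$ is nearly deterministic, or measuring the first factor produces a gain.

For $S\subseteq\{1,\dots,n\}$, let $D_S$ be the partial trace of $ff^*$ over the factors outside $S$.
Since $2\Pi_i-I$ exchanges the two copies of the $i$th factor,
\begin{equation}\label{eq:purity}
\tr D_S^2=\Bigl\langle\prod_{i\in S}(2\Pi_i-I)(f\otimes f),f\otimes f\Bigr\rangle .
\end{equation}
We write $S\sim\lambda$ when $S$ contains each index independently with probability $\lambda$.
Then $Q(f)=\E_{S\sim1/2}\tr D_S^2$.
When $\cH=L^2(\pi)$, it also follows that $Q(f)=\Box_{2,0}(f)$.

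\begin{proof}[Proof of Theorem A]
The upper bound is \eqref{eq:L4} and Proposition \ref{prop:main} with $g=h=f$.
For the lower bound, take unit vectors $\psi_i$ and let $\psi_S=\bigotimes_{i\in S}\psi_i$.
Then $\tr D_S^2\geq\ip{D_S\psi_S}{\psi_S}^2$, and
$\E_{S\sim1/2}\ip{D_S\psi_S}{\psi_S}=\ip{\bigotimes_iM_{\psi_i,1/2}f}{f}$.
Now apply Jensen's inequality.
\end{proof}

In the rest of this section, $\cH=L^2(\Sigma,\pi)$.
For bounded functions, the product vector may be taken to have modulus $1$.

\begin{cor}\label{cor:bounded}
For every $1$-bounded function $f$ on $\Sigma^n$, there is a product function $P$ such that $\Stab_{79/80}(f\bar P)\geq Q(f)^6$.
\end{cor}

\begin{proof}
Let $\psi_1,\dots,\psi_n$ attain $\beta=N_{39/40}(f)^2$.
By Theorem A, $\beta\geq Q(f)^2$, and we may suppose that $\beta>0$.
Write $\psi_i=\varphi_i|\psi_i|$, where $|\varphi_i|=1$, and put $d_i=1-\|\psi_i\|_1^2=1-|\ip{\psi_i}{\varphi_i}|^2$.
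As $|f|\leq1$,
\[
\beta=\E_{S\sim1/40}\ip{D_S\psi_S}{\psi_S}
\leq\E_{S\sim1/40}\prod_{i\in S}\|\psi_i\|_1^2
\leq\exp\Bigl(-\sum_i\frac{d_i}{40}\Bigr).
\]
By \eqref{eq:triangle},
\[
M_{\psi_i,39/40}\leq M_{\varphi_i,79/80}+\frac{d_i}{40}I\leq\Bigl(1+\frac{d_i}{20}\Bigr)M_{\varphi_i,79/80}.
\]
Further, $M_{\varphi_i,\rho}$ is $T_\rho$ conjugated by multiplication by $\varphi_i$.
Hence $\beta\leq\beta^{-2}\Stab_{79/80}(f\bar P)$, where $P=\bigotimes_i\varphi_i$.
\end{proof}

The form $\Box_{2,\rho}(f)$ is the average of $Q$ over random restrictions of $f$.
We now show that the restrictions may be removed at polynomial cost.

\begin{prop}\label{prop:unrestrict}
For each $\rho\in[0,1)$ there is a constant $C$, depending only on $\pi$ and $\rho$, such that $\Box_{2,\rho}(f)^C\leq Q(f)$ for all $1$-bounded functions $f$ on $\Sigma^n$.
\end{prop}

\begin{proof}
Put $\tau=1-\rho$ and $\Pi_J=\prod_{i\in J}\Pi_i$.
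Take $L\sim\tau$, let $f_z$ be the function on $\Sigma^L$ obtained by freezing the other coordinates at $z$, and let $J$ be a uniformly random subset of $L$.
Then
\[
\Box_{2,\rho}(f)=\E\,Q(f_z)\leq\E\,\|\Pi_J(f_z\otimes f_z)\|^2 .
\]
For $u\in\UU^J$ and $y\in\Sigma^{J^c}$, put $F_u(y)=|\widehat{f_y}(u)|^2$.
The last squared norm equals $\int_{\UU^J}\E[F_u\mid z]^2\wrt u$.
Given $J$, each other coordinate is frozen independently with probability $\rho'=\rho/(1-\tau/2)<1$.
By Lemma \ref{lem:hyper} and H\"older's inequality,
\[
\Box_{2,\rho}(f)\leq\E_J\int\Stab_{\rho'}(F_u)\wrt u
\leq\Bigl(\E_J\int\|F_u\|_1^2\wrt u\Bigr)^\theta\Bigl(\E_J\int\|F_u\|_2^2\wrt u\Bigr)^{1-\theta}.
\]
The second bracket is $\E\,Q(f_y)$, which is at most $1$.
The first is
\[
\E_{J\sim\tau/2}\|\Pi_J(f\otimes f)\|^2=\sum_d(1-\tau/2)^da_d,
\]
where $a_d$ is the squared norm of the component of $f\otimes f$ on which exactly $d$ of the commuting projections $\Pi_i$ vanish.
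Let $\lambda=2^{-1/2}$.
From \eqref{eq:purity} and the equality $\tr D_S^2=\tr D_{S^c}^2$, we see that $\E_{S\sim\lambda}\tr D_S^2=\sum_d(2\lambda-1)^da_d$.
In light of \eqref{eq:jensen}, it suffices to prove that
\begin{equation}\label{eq:half}
\bigl(\E_{S\sim\lambda}\tr D_S^2\bigr)^8\leq Q(f).
\end{equation}

Let the operators $D_S$ act on $\cH^{\otimes n}$ by tensoring with the identity, and take a second set $S'$.
Let $a$ and $b$ be unit vectors in $\cH^{\otimes S'}$ and in the complementary factor.
Let $\alpha$ and $\alpha'$ be the reduced states of $a$ on $S\cap S'$ and of $b$ on $S\setminus S'$.
Since $D_S^2\leq D_S$ and $\alpha'\leq I$,
\[
\|D_S(a\otimes b)\|^2\leq\tr\bigl(D_S(\alpha\otimes\alpha')\bigr)
\leq\tr(D_{S\cap S'}\alpha)\leq(\tr D_{S\cap S'}^2)^{1/2}.
\]
Now $D_{S'}$ is a nonnegative combination of projections $aa^*\otimes I$ with total weight at most $1$, so $\|D_SD_{S'}\|\leq(\tr D_{S\cap S'}^2)^{1/4}$.
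If $S$ and $S'$ are independent and $S,S'\sim\lambda$, then $S\cap S'\sim1/2$.
As $\tr D_S^2=\ip{D_Sf}{f}$,
\[
(\E\tr D_S^2)^2\leq\|\E D_Sf\|^2\leq\E\|D_SD_{S'}\|\leq Q(f)^{1/4},
\]
which is \eqref{eq:half}.
\end{proof}

\section{The inverse theorems for multilinear correlations}\label{sec:corr}

For later use we allow a \emph{twist}, that is, a product function $w$ on $X^n$, and write
\[
\Lambda_w(\bsf)=\E\,w(x)\prod_jf_j(x_j).
\]
We say that $\mu$ has \emph{order $r$} if there exist $\rho\in[0,1)$ and $C\geq1$ such that
\begin{equation}\label{eq:order}
|\Lambda_w(\bsf)|^C\leq\Box_{r,\rho}(f_j)
\end{equation}
for all $n$, all twists $w$, all inputs $\bsf$ and all $j$.
We show that pairwise connected data have order $k-1$, and then lower the order one step at a time.
The strategy of lowering the degree by means of dual functions is due to Peluse \cite{Pel19}, and random restrictions are used throughout \cite{BKM2, BKM4, BKLM6, BKLM7}.

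\begin{lem}\label{lem:start}
Every pairwise connected datum has order $k-1$.
\end{lem}

\begin{proof}
By symmetry, we may take $j=1$.
Colour the coordinates independently and uniformly with the colours $2,\dots,k$.
In each coordinate of colour $l$, condition on the entry of $x_l$.
The blocks are conditionally independent, and $f_l(x_l)$ does not depend on block $l$.
The twist is a product of functions of single blocks, each of which is independent of some other block, since $k\geq3$.
By \eqref{eq:box} and Jensen's inequality,
\[
|\Lambda_w(\bsf)|^{2^{k-1}}\leq\Box(f_1;S_2,\dots,S_k),
\qquad\text{where}\quad S_l\varphi=\E\bigl[\E[\varphi(x_1)\mid x_l]\bigm|x_1\bigr].
\]
Each $S_l$ is a positive semidefinite Markov operator on $L^2(\mu_1)$, and by connectedness it fixes only the constants.
So $S_l\leq T_\rho$ for some $\rho<1$, and Lemma \ref{lem:mono} applies.
\end{proof}

\begin{proof}[Proof of Theorem B]
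By Lemma \ref{lem:start}, $\mu$ has order $2$.
Apply Proposition \ref{prop:unrestrict}, Corollary \ref{cor:bounded} and \eqref{eq:jensen} in turn.
\end{proof}

\begin{defn}
Given an $r$-frame, write $y=(y_1,\dots,y_{r-1})$ for the first $r-1$ blocks and $x$ for the last.
A function of the free coordinates is \emph{elementary} if it has the form
\[
P_y(x)\prod_{l=1}^{r-1}b_l(y,x),
\]
where each $P_y$ is a product function, and each $b_l$ is $1$-bounded and does not depend on $y_l$.
\end{defn}

An elementary function remains elementary when more coordinates are frozen.
When $r=1$, the elementary functions are the product functions.
We write $\E^\fF$ and $\Lambda_w^\fF$ for averages over the free coordinates of a frame $\fF$.
Note that $\Lambda_w^\fF$ is again a twisted correlation for $\mu$.

\begin{lem}\label{lem:one}
Take $r\geq1$ and $\rho\in[0,1)$, and let $\fF$ be a random $r$-frame of rate $p_0=(1-\rho)/(40(r+1))$.
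For every $1$-bounded function $g$ on $\Sigma^n$,
\[
\E_\fF\max_{h\text{ elementary}}|\E^\fF gh|\geq\Box_{r+1,\rho}(g)^6 .
\]
\end{lem}

\begin{proof}
Take a random $(r+1)$-frame of rate $(1-\rho)/(r+1)$, and merge its last two blocks into one block $x$.
Given the merged frame, the division of this block is uniformly random.
Hence $\Box_{r+1,\rho}(g)=\E\,Q(\Delta_yg)$, where the expectation is over the merged frame and independent $y^0$ and $y^1$.

Apply Corollary \ref{cor:bounded} to each function $\Delta_yg$, and freeze each coordinate of $x$ with probability $79/80$.
We obtain product functions $P$, depending on $y^0$, $y^1$ and the new frame, such that
\[
\E\,|\E_x\,\Delta_yg(x)P(x)|\geq\E\,|\E_x\,\Delta_yg(x)P(x)|^2\geq\Box_{r+1,\rho}(g)^6 .
\]
Multiply each $P$ by a constant of modulus $1$ to make the inner mean nonnegative.
For each frame, fix the value of $y^1$ that maximises the average over $y^0$.
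Every factor of $\Delta_yg$ other than $g(y^0,x)$ is independent of some $y_l^0$.
So $\Delta_yg\cdot P$ is $g(y^0,x)$ times an elementary function of $(y^0,x)$.

The last colour now has probability $p_0$.
We freeze more coordinates to reduce the probabilities of the other colours to $p_0$.
By the triangle inequality, this does not decrease the expected maximum.
\end{proof}

\begin{prop}\label{prop:replace}
Suppose that $r\geq1$ and that $\mu$ has order $r+1$.
There exist $p>0$ and $C\geq1$ such that, for a random $r$-frame $\fF$ of rate $p$ on $X^n$, and all $w$ and $\bsf$,
\[
|\Lambda_w(\bsf)|^C\leq\E_\fF\max_{h_2,\dots,h_k\text{ elementary}}|\Lambda_w^\fF(f_1,h_2,\dots,h_k)| .
\]
\end{prop}

\begin{proof}
Let $\rho$ and $C_0$ be the constants for order $r+1$, and let $p_0$ be as in Lemma \ref{lem:one}.
Let $\delta_m(\fF)$ be the maximum of $|\Lambda_w^\fF(f_1,h_2,\dots,h_k)|$ over all $1$-bounded $h_2,\dots,h_k$ such that $h_2,\dots,h_m$ are elementary.
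Let $\fF_m$ be a random $r$-frame of rate $p_0^{m-1}/r$.
Clearly $\delta_1(\fF_1)\geq|\Lambda_w(\bsf)|$.
By Jensen's inequality, it suffices to show that
\begin{equation}\label{eq:step}
\E\,\delta_m(\fF_m)\geq\E\,\delta_{m-1}(\fF_{m-1})^{12C_0}\qquad\text{when $2\leq m\leq k$}.
\end{equation}

Fix $\fF_{m-1}$ and functions that attain $\delta=\delta_{m-1}(\fF_{m-1})$, and work on the free coordinates.
Let $g$ be the conditional expectation, given $x_m$, of the product of the twist and all the functions other than $h_m$.
Then $g$ is $1$-bounded, and the correlation with $h$ in the $m$th place equals $\E gh$.
Thus $\|g\|_2\geq\delta$.
Taking $h=\bar g$ and using \eqref{eq:order}, we see that $\Box_{r+1,\rho}(g)\geq\delta^{2C_0}$.

Take an independent random $r$-frame $\fF'$ of rate $p_0$ on the free coordinates, with frozen values drawn from $\mu$.
Keeping only the $m$th entries of these values gives a frame for $\mu_m$.
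Lemma \ref{lem:one} provides an elementary function $h$ for this frame.
The mean of $gh$ over the free coordinates is the average, over the other entries of the frozen values, of the correlation restricted by $\fF'$ with $h$ in the $m$th place.
So the expected modulus of this restricted correlation is at least $\delta^{12C_0}$.

Finally, freeze all coordinates on which the colours given by $\fF_{m-1}$ and $\fF'$ differ.
This does not decrease the expected modulus.
Now $h_2,\dots,h_{m-1}$ and $h$ are all elementary for the resulting frame, which is distributed as $\fF_m$.
This proves \eqref{eq:step}.
\end{proof}

The absence of abelian embeddings is used only in the next lemma.

\begin{lem}\label{lem:abelian}
Suppose that $\mu$ has no abelian embedding.
There exists $\rho_0\in(0,1)$ such that
\[
|\Lambda(f,P_2,\dots,P_k)|^2\leq\Stab_{\rho_0}(f)
\]
for all functions $f$ on $\Sigma_1^n$ and all product functions $P_2,\dots,P_k$.
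\end{lem}

\begin{proof}
Take functions $\varphi_2,\dots,\varphi_k$ of modulus $1$ on $\Sigma_2,\dots,\Sigma_k$, and put
\[
u=\E\Bigl[\prod_{j\geq2}\varphi_j(x_j)\Bigm|x_1\Bigr],\qquad\theta=1-\|u\|_2^2 .
\]
We claim that $\Var u\leq C\theta$.
Choose $\varphi_1$ of modulus $1$ such that $\varphi_1u=|u|$.
As $|u|\leq1$,
\begin{equation}\label{eq:near}
\|u-\bar\varphi_1\|_2^2\leq\theta
\qquad\text{and}\qquad
\E\Bigl|\prod_{j}\varphi_j(x_j)-1\Bigr|^2=2-2\E|u|\leq2\theta .
\end{equation}
Consider the free abelian group with basis $[a]$, where $a\in\bigsqcup_j\Sigma_j$, and its quotient by the elements $\sum_j[x_j]$, where $x\in X$.
By hypothesis, the natural map from $\Sigma_1$ to this quotient is constant.
So for $a,b\in\Sigma_1$ there are integers $m_x$, depending only on $X$, $a$ and $b$, such that $[a]-[b]=\sum_xm_x\sum_j[x_j]$.
Hence
\[
\varphi_1(a)\bar\varphi_1(b)=\prod_{x\in X}\Bigl(\prod_j\varphi_j(x_j)\Bigr)^{m_x}=1+O(\theta^{1/2}),
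\]
and the claim follows from \eqref{eq:near}.

Choose $\rho_0<1$ such that $C(\rho_0^{-1}-1)\leq1$.
Then
\[
\|T_{\rho_0}^{-1/2}u\|_2^2=1-\theta+(\rho_0^{-1}-1)\Var u\leq1 .
\]
Up to a constant of modulus $1$, the correlation in the statement is $\E f\cdot(u_1\otimes\dots\otimes u_n)$, where each $u_i$ is of the above form.
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

The following result contains Theorem C, by \eqref{eq:jensen}.

\begin{thm}\label{thm:descent}
Suppose that $\mu$ has no abelian embedding.
Then $\mu$ has order $2$.
Moreover, there exist $\rho\in(0,1)$ and $C$ such that $|\Lambda(\bsf)|^C\leq\Stab_\rho(f_j)$ for all inputs $\bsf$ and all $j$.
\end{thm}

\begin{proof}
Suppose that $\mu$ has order $r+1$.
We prove \eqref{eq:order} for all twists when $r\geq2$, and for $w=1$ when $r=1$.
This suffices, by Lemma \ref{lem:start}, downward induction and the equality $\Box_{1,\rho}=\Stab_\rho$.
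By symmetry, we may take $j=1$.

Fix an $r$-frame $\fF$ and elementary functions $h_2,\dots,h_k$, and let $\delta=|\Lambda_w^\fF(f_1,h_2,\dots,h_k)|$.
Apply \eqref{eq:box} in the first $r-1$ blocks to remove all the factors $b_l$ of the $h_j$.
The operation $\Delta_y$ turns the remaining factor of $h_j$ into a product function $P_j$ on the last block, depending on $y^0$ and $y^1$.
If $r\geq2$, it turns $w$ into a constant of modulus $1$.
Therefore
\[
\delta^{2^{r-1}}\leq\E_{y^0,y^1}|\Lambda(\Delta_yf_1,P_2,\dots,P_k)|,
\]
where the correlation is taken over the last block.
By Lemma \ref{lem:abelian},
\[
\delta^{2^r}\leq\E_{y^0,y^1}\Stab_{\rho_0}(\Delta_yf_1).
\]

The right hand side does not involve the $h_j$.
Its average over a random frame of rate $p$ is $\Box(f_1;T_{1-rp},\dots,T_{1-rp},T_\rho)$, where $\rho=1-rp(1-\rho_0)$.
By Lemma \ref{lem:mono}, this is at most $\Box_{r,\rho}(f_1)$.
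Proposition \ref{prop:replace} and Jensen's inequality now give \eqref{eq:order}.
\end{proof}

\section{Parallel repetition of XOR games}

Proposition \ref{prop:replace} has content even when the correlation is exponentially small in $n$, and it leaves a fixed proportion of the coordinates free.
We combine it with a count of additive quadruples in the manner of Gowers \cite{Gow01}.
Such counts were introduced into parallel repetition in \cite{BrKM}.

We write $\hat A$ additively, and $|v|$ denotes the number of nonzero entries of a vector $v$.

\begin{lem}\label{lem:section}
Let $\varpi\colon B\to\hat A$ be a surjective homomorphism of finite abelian groups with no homomorphic section, and take $\kappa\in(0,1)$.
There exist $C,c>0$ with the following property.
If $L\subseteq\{1,\dots,n\}$ and $b\colon\hat A^n\to B^L$ satisfies $\varpi(b_i(s))=s_i$ for all $s$ and all $i\in L$, then
\[
\E_{s^1+s^2=s^3+s^4}\,(1-\kappa)^{|b(s^1)+b(s^2)-b(s^3)-b(s^4)|}\leq Ce^{-c|L|}.
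\]
\end{lem}

\begin{proof}
Let $\eta$ be the probability that $b(s^1)+b(s^2)-b(s^3)-b(s^4)$ is zero.
By the Cauchy--Schwarz inequality, every other value has probability at most $\eta$.
So for $a>0$, the expectation is at most
\[
(1-\kappa)^{a|L|}+\eta\cdot\#\{v\in B^L:|v|\leq a|L|\}.
\]
The exponential growth rate of the last cardinality tends to $0$ with $a$.
Hence it suffices to show that $\eta$ is exponentially small in $|L|$.

Write $B[m]$ and $\hat A[m]$ for the subgroups annihilated by $m$.
Decompose $\hat A$ into cyclic groups.
As there is no section, some generator, of order $m$ say, has no preimage in $B[m]$.
Thus $\varpi(B[m])$ has index at least $2$ in $\hat A[m]$.

Let $\Gamma$ be the graph of $b$, and take $K$ and $\Gamma'$ from Theorem \ref{thm:bsg}.
The projection of $\Gamma'$ to $\hat A^n$ has density at least $1/K$ in some coset of $\hat A[m]^n$.
Let $\Gamma''$ be the part of $\Gamma'$ above this coset.
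If two points $(s,b(s))$ and $(s',b(s'))$ of $\Gamma''$ have the same $m$th multiple, then $s_i-s_i'\in\varpi(B[m])$ for all $i\in L$.
So $\{m\gamma:\gamma\in\Gamma''\}$ has at least $2^{|L|}/K$ elements.
These all have the same first component, and $\Gamma'$ is a graph, so the corresponding translates of $\Gamma'$ are disjoint.
They lie in the $(m+1)$-fold sumset of $\Gamma'$, whence $2^{|L|}\leq K^2=(2/\eta)^{2C_m}$.
\end{proof}

We recall the statement that remains to be proved.

\begin{thmD}
Let $\cG$ be an XOR game with $\val(\cG)<1$.
Suppose either that $k=3$ and $\mu$ is pairwise connected, or that $\mu$ has no abelian embedding.
Then there exists $c>0$, depending only on $\cG$, such that $\val(\cG^n)\leq e^{-cn}$ for all $n$.
\end{thmD}

\begin{proof}
Since $\val(\cG^n)\leq\val(\cG)<1$, a bound of the form $Ce^{-cn}$ suffices.
Take maps $F_j$ that win with probability $\epsilon$.
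For $s\in\hat A^n$, let $w_s$ be the twist $\overline{s\circ t}$.
By the orthogonality of characters,
\[
\epsilon=\E_s\,\Lambda_{w_s}(s\circ F_1,\dots,s\circ F_k).
\]
By Lemma \ref{lem:start} or Theorem \ref{thm:descent}, $\mu$ has order $2$, so we may apply Proposition \ref{prop:replace} with $r=1$ for each $s$.
The set $L$ of free coordinates has at least $pn/2$ elements, except with probability at most $e^{-pn/8}$.

For $\chi\in\hat A$, let $\cU(\chi)$ be the compact set of all functions
\[
u=\E\Bigl[\,\overline{\chi(t(x))}\prod_{j\geq2}\varphi_j(x_j)\Bigm|x_1\Bigr]
\]
on $\Sigma_1$, where $|\varphi_j|=1$.
By Jensen's inequality, it is enough to prove that
\begin{equation}\label{eq:goal}
\delta\coloneqq\E_s\Bigl|\E_{y\sim\mu_1^L}\,s(F(y))\prod_{i\in L}u_{s,i}(y_i)\Bigr|\leq Ce^{-c|L|}
\end{equation}
for all maps $F\colon\Sigma_1^L\to A^n$ and all choices of $u_{s,i}\in\cU(s_i)$.

Let $G$ be the compact abelian Lie group of all tuples $(\varphi_1,\dots,\varphi_k,\chi)$, where $|\varphi_j|=1$ and $\chi\in\hat A$, such that $\prod_j\varphi_j(x_j)=\chi(t(x))$ for all $x\in X$.
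Let $G_e$ be its identity component.
Put $B=G/G_e$, and let $\varpi\colon B\to\hat A$ be induced by the last entry.
We make three observations.
\begin{enumerate}
\item The map $\varpi$ has no homomorphic section.
Indeed, $G\cong G_e\times B$, so a section would lift to a homomorphism $\chi\mapsto(\varphi_1^\chi,\dots,\varphi_k^\chi,\chi)$.
By duality, $\varphi_j^\chi=\chi\circ a_j$ for some maps $a_j\colon\Sigma_j\to A$, and these maps would win $\cG$ with probability $1$.
\item If $u\in\cU(\chi)$ and $|u|=1$, then $G$ has an element with first entry $\bar u$ and last entry $\chi$.
This is the case of equality in the triangle inequality.
\item An element of $G$ with $\chi=0$ and $\varphi_1$ constant lies in $G_e$.
Indeed, either hypothesis on $\mu$ forces every $\varphi_j$ to be constant, and the tuples of constants with product $1$ form a torus.
\end{enumerate}

Suppose that some $\chi$ is not in the image of $\varpi$.
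By (2) and compactness, there exists $\kappa>0$ such that $\|u\|_1\leq1-\kappa$ for all $u\in\cU(\chi)$.
Then $\delta\leq(1-\kappa/|A|)^{|L|}$, and \eqref{eq:goal} holds.

We may therefore suppose that $\varpi$ is surjective.
For $u\in\cU(\chi)$, choose an element of $G$ with last entry $\chi$ that minimises $\|\varphi_1-\bar u\|_\infty$, and let $\beta(u,\chi)$ be its image in $B$.
We claim that there exists $\kappa\in(0,1)$ such that, if $u_l\in\cU(\chi_l)$ and $\chi_1+\chi_2=\chi_3+\chi_4$, then
\begin{equation}\label{eq:rigid}
|\E\,u_1u_2\bar u_3\bar u_4|\leq1-\kappa
\qquad\text{or}\qquad
\beta(u_1,\chi_1)+\beta(u_2,\chi_2)=\beta(u_3,\chi_3)+\beta(u_4,\chi_4).
\end{equation}
If not, take a sequence of counterexamples with $\kappa\to0$, along which the $\chi_l$ are fixed, and the $u_l$ and the chosen elements of $G$ converge.
The limits $u_l$ have modulus $1$, and $u_1u_2\bar u_3\bar u_4$ is constant.
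By (2), the limits $\gamma_l$ of the chosen elements have first entries $\bar u_l$.
By (3), $\gamma_1\gamma_2\gamma_3^{-1}\gamma_4^{-1}\in G_e$.
As $G_e$ is open, the second alternative in \eqref{eq:rigid} holds eventually, which is a contradiction.

Write $U_s(y)=\prod_{i\in L}u_{s,i}(y_i)$, and choose constants $c_s$ of modulus $1$ such that
\[
\delta=\E_y\E_s\,c_sU_s(y)\,s(F(y)).
\]
For each $y$, the inner mean is a Fourier coefficient of the function $s\mapsto c_sU_s(y)$ on $\hat A^n$.
The fourth power of its modulus is at most the sum of the fourth powers of the moduli of all the coefficients.
Hence
\begin{align*}
\delta^4&\leq\E_{s^1+s^2=s^3+s^4}\bigl|\E_y\,U_{s^1}U_{s^2}\bar U_{s^3}\bar U_{s^4}\bigr|\\
&=\E_{s^1+s^2=s^3+s^4}\prod_{i\in L}\bigl|\E\,u_{s^1,i}u_{s^2,i}\bar u_{s^3,i}\bar u_{s^4,i}\bigr| .
\end{align*}
Put $b_i(s)=\beta(u_{s,i},s_i)$.
By \eqref{eq:rigid}, the last expression is at most the expectation in Lemma \ref{lem:section}.
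This proves \eqref{eq:goal}, and hence the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BRS11} B. Barak, P. Raghavendra and D. Steurer, \emph{Rounding semidefinite programming hierarchies via global correlation}, Proc. FOCS 2011.

\bibitem{BBKLM} A. Bhangale, M. Braverman, S. Khot, Y. P. Liu and D. Minzer, \emph{Parallel repetition for 3-player XOR games}, Proc. STOC 2025.

\bibitem{BBKLMM} A. Bhangale, M. Braverman, S. Khot, Y. P. Liu, D. Minzer and K. Mittal, \emph{An analytical approach to parallel repetition via CSP inverse theorems}, preprint, 2025.

\bibitem{BKLM6} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, \emph{On approximability of satisfiable $k$-CSPs: VI}, preprint, 2024.

\bibitem{BKLM7} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, \emph{On approximability of satisfiable $k$-CSPs: VII}, preprint, 2024.

\bibitem{BKLM-lines} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, \emph{Reasonable bounds for combinatorial lines of length three}, preprint, 2024.

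\bibitem{BKM1} A. Bhangale, S. Khot and D. Minzer, \emph{On approximability of satisfiable $k$-CSPs: I}, Proc. STOC 2022.

\bibitem{BKM2} A. Bhangale, S. Khot and D. Minzer, \emph{On approximability of satisfiable $k$-CSPs: II}, Proc. STOC 2023.

\bibitem{BKM4} A. Bhangale, S. Khot and D. Minzer, \emph{On approximability of satisfiable $k$-CSPs: IV}, Proc. STOC 2024.

\bibitem{BrKM} M. Braverman, S. Khot and D. Minzer, \emph{Parallel repetition for the GHZ game: exponential decay}, Proc. FOCS 2023.

\bibitem{CLL26} M. G. Cowling, J. Li and C.-W. Liang, \emph{The Brascamp--Lieb inequality on compact Lie groups and its extinction on homogeneous Lie groups}, arXiv:2602.10647.

\bibitem{Gow01} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. \textbf{11} (2001), 465--588.

\bibitem{HM13} A. W. Harrow and A. Montanaro, \emph{Testing product states, quantum Merlin--Arthur games and tensor optimization}, J. ACM \textbf{60} (2013), Article 3.

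\bibitem{Mos10} E. Mossel, \emph{Gaussian bounds for noise correlation of functions}, Geom. Funct. Anal. \textbf{19} (2010), 1713--1756.

\bibitem{OD14} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{Pel19} S. Peluse, \emph{On the polynomial Szemer\'edi theorem in finite fields}, Duke Math. J. \textbf{168} (2019), 749--774.

\bibitem{Raz98} R. Raz, \emph{A parallel repetition theorem}, SIAM J. Comput. \textbf{27} (1998), 763--803.

\bibitem{SW22} M. Soleimanifar and J. Wright, \emph{Testing matrix product states}, Proc. SODA 2022.

\bibitem{TV06} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
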